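\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\la}{\langle}
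\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}
\allowdisplaybreaks

\title{Steady Navier--Stokes Flow Past a Wedge \\ and the Falkner--Skan Boundary Layer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Falkner--Skan profiles are the boundary layer approximation to viscous flow past a wedge of opening $\beta\pi$, $0\le\beta<2$. For the flat wall, $\beta=1$, the approximation is exact. For a genuine wedge, the Navier--Stokes flow being approximated was not known to exist. We construct it for all $\beta$ in a neighborhood of $1$ and for every viscosity. The solution fills the whole exterior of the wedge, sharp tip included, with no forcing and no inflow boundary. It does not separate, and it agrees with the Falkner--Skan flow up to a relative error $O(\Rey^{-1/2})$, where $\Rey$ is the local Reynolds number. For every $\beta\in[0,2)$ we obtain a solution with the same asymptotics outside a neighborhood of the tip of viscous size. The proof turns the linearized Navier--Stokes equations into a parabolic evolution in which the tangential frequency is the time variable.
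\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

We study the stationary Navier--Stokes system outside an infinite wedge:
\begin{equation}\label{NS}
\left.\begin{aligned}
&\bu\cdot\nabla\bu+\nabla p=\nu\Delta\bu,\qquad \dv\bu=0\\
&\bu=0\ \text{ on the faces }\theta=0,\ \theta=(2-\beta)\pi
\end{aligned}\ \right|\quad X+iY=re^{i\theta},\quad 0<\theta<(2-\beta)\pi .
\end{equation}
Here $0\le\beta<2$, and we call the fluid domain $\mathcal W_\beta$. The solid is a semi-infinite plate for $\beta=0$ and a flat wall for $\beta=1$. Away from the solid, the velocity should follow the potential flow
\[
\bu_E=\nabla^\perp\Big(\frac{r^{1+m}\sin((1+m)\theta)}{1+m}\Big),\qquad m=\frac{\beta}{2-\beta},\qquad \nabla^\perp=(\p_Y,-\p_X),
\]
which arrives along the bisector, leaves along the two faces, and has speed $|\bu_E|=r^m$.

Three features make \eqref{NS} difficult: (a) $\nu$ can be scaled out, so small viscosity is of no help; (b) the local Reynolds number takes every value, so a Stokes corner flow, a fully nonlinear region and a thin boundary layer must be found together; (c) the dissipation is infinite, so Leray's energy method does not apply directly.

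Following \cite{Iyer}, the rigorous literature on such flows can be divided in two.
\begin{itemize}
\item[(PR)] Results on the Prandtl equations. Existence is due to Oleinik \cite{OS}, and solutions starting at the tip of a wedge were constructed by Gao, Zhang and Zhao \cite{GZZ}. Serrin \cite{Serrin} showed that the self-similar profiles attract downstream. Rates were obtained for $\beta=0$ in \cite{IyerB,WZ,JLY,GaoZhao} and for all $\beta\in[0,2)$ by Iyer \cite{Iyer}.
\item[(NS)] Results that derive the boundary layer from Navier--Stokes. For a motionless wall, the first were those of Guo and Iyer \cite{GI} and G\'erard-Varet and Maekawa \cite{GVM}, followed by Gao and Zhang \cite{GZ}. Unbounded walls were reached by Iyer and Masmoudi \cite{IM} near the Blasius layer, and by Gao and Xin \cite{GX} in a convergent channel.
\end{itemize}
This paper belongs to (NS), which is the application that \cite{Iyer} names as a motivation for its method.

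\subsection{Wedge Flows \& Main Results}

Falkner and Skan \cite{FS} described the layer on each face by the solution of
\begin{equation}\label{FSode}
f'''+ff''+\beta(1-(f')^2)=0,\qquad f(0)=f'(0)=0,\qquad f'(\infty)=1 .
\end{equation}
For $\beta\ge0$ there is exactly one solution with $0<f'<1$ on $(0,\infty)$, and it has $f''>0$ on $[0,\infty)$; see \cite{Coppel} and \cite[Ch.~XIV]{Hartman}. We map $\mathcal W_\beta$ onto the half-plane $\HH=\{y>0\}$ by
\begin{equation}\label{zdef}
z=x+iy:=\Big(\frac{2}{(1+m)\nu}\Big)^{1/2}(re^{i\theta})^{\frac{1+m}{2}},\qquad \Rey:=|z|^2=\frac{2\,r^{1+m}}{(1+m)\nu}.
\end{equation}
Then $\bu_E=\nu\nabla^\perp_{X,Y}(xy)$. The \textbf{Falkner--Skan flow} and its wall shear are
\[
\bu_{FS}:=\nu\nabla^\perp_{X,Y}\big(xf(y)\big),\qquad \tau_{FS}(X):=f''(0)\sqrt{\tfrac{(1+m)\nu}{2}}\,X^{\frac{3m-1}{2}} .
\]
We write $\tau_w(X):=\nu\p_Yu_1(X,0)$ for the wall shear of a solution of \eqref{NS}. When $\beta=1$, $\bu_{FS}$ is the exact solution of Hiemenz \cite{Hiemenz}. For $\beta\neq 1$ it is not a solution. The two closest earlier results are the following.

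\begin{theorem}[Iyer \cite{Iyer}, informal statement]
Let $m\ge0$. A solution of the Prandtl equations on $\{X>1\}$ whose datum is a small, localized, compatible perturbation of the Falkner--Skan profile converges to that profile at the rate $X^{-\frac12-\frac{3m}{2}+\frac1{200}}$.
\end{theorem}

\begin{theorem}[Iyer--Masmoudi \cite{IM}, informal statement]
Let $m=0$ and let $\nu$ be small. Prescribe inflow data on the side of a quadrant through a high order boundary layer expansion whose leading term is near the Blasius profile. Then there is a Navier--Stokes solution in the quadrant which obeys Prandtl's expansion with error $O(\sqrt\nu)$, uniformly downstream.
\end{theorem}

The first concerns the reduced model, and the second a pressureless flow with the leading edge cut away. Two questions remain.
\begin{itemize}
\item[(Q1)] Does \eqref{NS} have a solution on all of $\mathcal W_\beta$, described by Falkner and Skan's approximation?
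\item[(Q2)] For which $\beta$ is $\bu_{FS}$ the downstream limit of a Navier--Stokes flow?
\end{itemize}
Such flows have long been computed numerically (see \cite{VD} for the plate), but to our knowledge (Q1) has been open for every $\beta\ne1$. We answer (Q1) on an interval of angles, and (Q2) for all angles.

\begin{theorem}[Flow Past a Sharp Wedge]\label{thm:1}
There are absolute constants $\delta_*,c_*,C>0$ with the following property. Let $|1-\beta|\le\delta_*$ and $\nu>0$. Then \eqref{NS} has a solution on $\mathcal W_\beta$ which is symmetric about the bisector and smooth up to the faces, with $\bu$ continuous and locally $H^1$ up to the tip. Moreover:
\begin{itemize}
\item[(i)] At every point of $\mathcal W_\beta$, respectively of the face,
\begin{equation}\label{main}
\frac{|\bu-\bu_{FS}|}{|\bu_E|}\le \frac{C|1-\beta|}{\sqrt{\Rey}},\qquad \Big|\frac{\tau_w}{\tau_{FS}}-1\Big|\le \frac{C|1-\beta|}{\sqrt{\Rey}} .
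\end{equation}
Both left-hand sides are $o(\Rey^{-1/2})$ as $\Rey\to\infty$.
\item[(ii)] The flow does not separate: $\tau_w(X)>0$ for all $X>0$.
\item[(iii)] We have $\bu=\nu\nabla_{X,Y}^\perp(xf(y)+\phi)$ with $\|\phi\|_{\cX}\le c_*$, in the norm \eqref{Xnorm}. No other solution has this form.
\end{itemize}
\end{theorem}

\begin{theorem}[All Angles, Away From the Tip]\label{thm:2}
There are absolute constants $R_*,C$ with the following property. Let $0\le\beta<2$ and $\nu>0$. Then \eqref{NS} has a smooth symmetric solution on $\mathcal W_\beta\cap\{\Rey>R_*\}$ which satisfies (i) and (ii) in that region.
\end{theorem}

In the usual boundary layer variable, these theorems give a global inviscid limit.

\begin{corollary}[Inviscid Limit]\label{cor}
Let $\bu$ be either of the above solutions, and set $\eta:=\sqrt{\frac{1+m}{2\nu}}\,r^{\frac{1+m}{2}}\theta$. Then, in the part of its domain between the face $\theta=0$ and the bisector,
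\[
|\bu-f'(\eta)\,\bu_E|\le C\sqrt{(1+m)\nu}\;r^{\frac{m-1}{2}} .
\]
The rate is sharp. On the bisector, $|\bu-f'(\eta)\bu_E|\,\big/\big(\sqrt{(1+m)\nu/2}\;r^{\frac{m-1}{2}}\big)\to\int_0^\infty(1-f')$ as $\Rey\to\infty$.
\end{corollary}

\begin{remark}\textit{What remains open:} We do not solve (Q1) for $|1-\beta|>\delta_*$. In particular the semi-infinite plate remains open, and we have not computed $\delta_*$. Theorem \ref{thm:2} does not prescribe data on the arc $\{\Rey=R_*\}$, so for $\beta=0$ it does not contain the result of \cite{IM}.
\end{remark}

\begin{remark}\textit{The excluded region:} The disc omitted in Theorem \ref{thm:2} has radius $((1+m)R_*\nu/2)^{1/(1+m)}$. It shrinks to the tip as $\nu\to0$, and it is the region where the assumptions of boundary layer theory fail.
\end{remark}

\begin{remark}\textit{The limit $m\to\infty$:} The constants in Theorem \ref{thm:2} are uniform in $m$. For the Prandtl stability problem, such uniformity is left open in \cite{Iyer}.
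\end{remark}

\subsection{Main Ideas}

\noindent\underline{\textsc{Conformal Coordinates:}} The variables \eqref{zdef} are optimal coordinates in the sense of Kaplun \cite{Kaplun}. In them, $xf(y)$ is harmonic outside the layer up to Gaussian errors, so it already contains the displacement of the outer flow. Its residual is confined to the layer and has size $|1-\beta|/|z|$. This is small enough that no higher order expansion is needed.

\medskip
\noindent\underline{\textsc{Frequency as Time:}} The main part $\cL$ of the linearized operator involves $x$ only through $\p_x^2$ and $x\p_x$. A Fourier transform turns $x\p_x$ into a derivative in the frequency $k$, as it does for Kelvin's waves in a linear flow. The elliptic equation $\cL\phi=G$ then becomes a parabolic evolution running from $k=\infty$ to $k=0$. Viscosity controls large $k$, and Prandtl stability controls small $k$. The middle range, where there is no small parameter, is crossed by Gr\"onwall's inequality.

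\medskip
\noindent\underline{\textsc{Two Multipliers:}} The first is the quotient $q=\phi/f'$, which comes from \cite{GI,GZ,IM} and underlies the good unknown of \cite{Iyer}. It controls the wall shear but leaves a lower order error. The second is the perturbed Bernoulli head $h$ with a Gaussian weight. At $k=0$ this is the self-adjoint structure of Libby and Fox \cite{LF} and Chen and Libby \cite{CL}, used also in \cite{GaoZhao}. We obtain its spectral gap from the positive supersolution $-f'''$. For $k>0$ the head does not vanish at the wall, and each multiplier absorbs the errors of the other.

\medskip
\noindent\underline{\textsc{No Loss in the Reynolds Number:}} The resulting norm controls $\nabla\phi$ in $L^\infty$ with no power of $\Rey$. The nonlinear problem is therefore a contraction.

\section{Derivation of the Perturbation System}

Throughout, $\beta\in[0,2)$ and $\eps:=1-\beta$. Constants in $\lesssim$ and $\sim$ are absolute. We write $\la s\ra=(1+s^2)^{1/2}$, and a prime denotes $\p_y$.

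\subsection{The Background Profile}

Set
\[
U:=f',\qquad \alpha:=U'(0),\qquad g:=-U'',\qquad w(y):=\exp\int_0^yf .
\]
Equation \eqref{FSode} and its derivative give
\begin{equation}\label{prof}
g=fU'+\beta(1-U^2)>0\ \ (y>0),\qquad (wU')'=-\beta w(1-U^2),\qquad (wg)'=(1-2\beta)wUU' .
\end{equation}

\begin{lemma}\label{lem:prof}
We have $\alpha\sim1$, $U\sim\min(y,1)$, $0\le y-f\lesssim1$, and
\[
(1-U)+U'\lesssim w^{-1},\qquad g\lesssim\la y\ra w^{-1},\qquad \int_y^\infty\la s\ra^nw^{-1}\,ds\le C_n\la y\ra^nw^{-1}.
\]
All derivatives of $w(1-U)$, $wU'$ and $wg$ grow at most polynomially.
\end{lemma}

The proof is in Appendix \ref{app}. In particular, $w$ grows like a Gaussian.

\subsection{Conformal Formulation}

Write $\bu=\nu\nabla_{X,Y}^\perp\psi$. From now on derivatives are taken in $(x,y)$, and $\nabla^\perp=(\p_y,-\p_x)$. The Jacobian of $z\mapsto X+iY$ is a constant multiple of $|z|^{2\eps}$. The vorticity equation is therefore $\Delta\omega=\nabla^\perp\psi\cdot\nabla\omega$ with $\omega=|z|^{-2\eps}\Delta\psi$. Put $\ba:=\nabla\log|z|^{2\eps}=2\eps(x,y)/|z|^2$. Since $\dv\ba=0$, this equation is
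\begin{equation}\label{psi}
\Delta^2\psi-\dv\big((2\ba+\nabla^\perp\psi)\Delta\psi\big)+\big(|\ba|^2+\ba\cdot\nabla^\perp\psi\big)\Delta\psi=0,\qquad \psi=\psi_y=0\ \text{ at }y=0 .
\end{equation}
Symmetry about the bisector means that $\psi$ is odd in $x$. Set
\[
\psi=xf(y)+\phi,\qquad \Omega:=\Delta\phi,\qquad Z:=U\Omega+g\phi,\qquad b:=\frac{2\eps\,y(yU+f)}{|z|^2}.
\]
We have $\Delta(xf)=xU'$ and
\[
\ba\cdot\nabla^\perp(xf)=2\eps U-b,\qquad x\,\ba\cdot\nabla^\perp\phi=2\eps\phi_y-y\,\ba\cdot\nabla\phi,\qquad U'''+fU''+(1-2\beta)UU'=0 .
\]
With these identities, \eqref{psi} becomes
\begin{equation}\label{pert}
\cL\phi+\mathcal R+\mathcal P\phi+\mathcal Q[\phi,\phi]=0,
\end{equation}
where, writing $\tilde\Omega=\Delta\tilde\phi$,
\begin{align*}
\cL\phi&:=\Delta\Omega+(f\Omega)_y+(1-2\beta)\big(Z+(U'\phi)_y\big)-xZ_x,\\
\mathcal R&:=4\eps x|z|^{-2}(yg-\beta U')-b\,xU',\\
\mathcal P\phi&:=-2\dv(\ba\Omega)+(|\ba|^2-b)\Omega-yU'\,\ba\cdot\nabla\phi,\\
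\mathcal Q[\phi,\tilde\phi]&:=-\dv(\tilde\Omega\,\nabla^\perp\phi)+\tilde\Omega\;\ba\cdot\nabla^\perp\phi .
\end{align*}

\subsection{Good Variables \& Algebraic Structure}

For odd functions we take the unitary sine transform in $x$, with dual variable $k>0$, and we denote a function and its transform by the same letter. The operator $-x\p_x$ becomes $\p_k(k\,\cdot)$. Hence $\Omega=\phi''-k^2\phi$ and
\begin{equation}\label{Lk}
\cL\phi=\p_k(kZ)+B_k\phi,\qquad B_k\phi:=\Omega''-k^2\Omega+(f\Omega)'+(1-2\beta)\big(Z+(U'\phi)'\big).
\end{equation}
The good variables are
\[
q:=\frac{\phi}{U},\qquad V:=q',\qquad h:=-\int_y^\infty Z,\qquad \Pi:=k^2\int_y^\infty U^2q .
\]
The no-slip condition becomes $q|_{y=0}=0$. Direct computation gives
\begin{equation}\label{alg}
\begin{gathered}
Z=h'=(U^2V)'-k^2U^2q,\qquad h=U^2V+\Pi,\\
\Omega=U(V'-k^2q)+2U'V-gq=\frac{h'}{U}-gq .
\end{gathered}
\end{equation}

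Our a priori estimates are proved on the following class. Let $\cC$ consist of the smooth functions $q(k,y)$ on $(0,\infty)\times[0,\infty)$ such that
\begin{itemize}
\item $q(k,0)=0$, and $q=0$ for $k$ outside a compact subset of $(0,\infty)$;
\item $q$, $w\Omega$ and all their derivatives decay exponentially as $y\to\infty$, uniformly in $k$.
\end{itemize}
By Lemma \ref{lem:prof}, $wZ$ and $wh$ then decay exponentially too. This justifies the integrations by parts below.

\section{Norms \& Embeddings}

\subsection{Energy and Dissipation Functionals}

At fixed $k$, integrals are over $y\in(0,\infty)$. We write $\la F_1,F_2\ra=\int F_1F_2$, $|F|_2^2=\int F^2$ and $|F|_w^2=\int F^2w$. For $q\in\cC$, define
\begin{gather*}
\cE:=\int U^2(V^2+k^2q^2),\qquad \cD:=\int U\big((V')^2+k^2V^2+k^4q^2\big)+\alpha V(0)^2+\cE,\\
\cH:=\int h^2w,\qquad \cK:=\int\frac{(h')^2}{U}\,w,\qquad \tn{q}^2:=\int_0^\infty\big(\la k\ra^2(\cD+\cH)+\cK\big)\,dk .
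\end{gather*}
Since $U\le1$, we have $\cD\ge(1+k^2)\cE$.

In physical space, $\|\cdot\|$ is the norm of $L^2(\HH)$, $\|F\|_w:=\|w^{1/2}F\|$, and $\kappa:=\min(|z|,1)^{1/2}$. The solution space $\cX$ is the Hilbert space of odd $\phi\in H^2_{loc}(\overline\HH)$, with $\phi=\phi_y=0$ at $y=0$, for which
\begin{equation}\label{Xnorm}
\|\phi\|_\cX^2:=\|\nabla\phi\|_{H^1}^2+\|\nabla\phi_x\|_{H^1}^2+\|\Omega\|_w^2+\|\kappa^{-1}\Omega_x\|^2<\infty .
\end{equation}
The data space $\cY$ consists of the sources $G=\dv\bG+G_0$, with $G_1$ even and $G_2,G_0$ odd in $x$, for which
\[
\|G\|_\cY:=\|\bG\|_w+\|\kappa\,\p_x\bG\|+\|\kappa\la y\ra^{-1}G_0\|_w<\infty .
\]
We regard the pair $(\bG,G_0)$ as the datum, and set $(G,\chi):=\iint_\HH(G_0\chi-\bG\cdot\nabla\chi)$.

\subsection{Hardy Inequalities and $L^2$ Bounds on Good Variables}

\begin{lemma}
The following inequalities hold:
\begin{align}
\int F^2&\lesssim\int\big(U(F')^2+U^2F^2\big),\label{H1}\\
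\int(y^2+y^{-2})\frac{F^2}{w}&\lesssim\int\frac{(F')^2}{w}&&\text{if $F(y)$ is bounded and }F(0)=0,\label{H2}\\
\|\kappa^{-1}F\|&\lesssim\|\sqrt U\nabla F\|+\|F\|,\label{H3}\\
\big\||z|^{-3/2}F\big\|&\lesssim\big\||z|^{-1/2}F_x\big\|&&\text{if $F(x,y)$ is odd in }x.\label{H4}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{H1}, cut $F$ off to $y\le2$ and use $\int F^2\le4\int y^2(F')^2$.

For \eqref{H2}, integrate by parts to get $\int f^2F^2/w=\int(UF^2+2fFF')/w$. Hence $\int f^2F^2/w\le\int(2F^2+4(F')^2)/w$. Since $f\ge y-C$, the term $2F^2$ is absorbed outside a bounded interval. On that interval the classical Hardy inequality applies.

For \eqref{H3}, we may cut $F$ off to $|z|\le2$. The field $\mathbf c=\frac{y}{|z|}(0,1)+\frac{y^2}{|z|^3}(x,y)$ satisfies $\dv\mathbf c=1/|z|$ and $|\mathbf c|\le2y/|z|$. Therefore
\[
\iint\frac{F^2}{|z|}=-2\iint F\,\mathbf c\cdot\nabla F\le4\big\||z|^{-1/2}F\big\|\,\|\sqrt y\,\nabla F\| .
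\]

For \eqref{H4}, fix $y$ and put $s=x+y$, which is comparable to $|z|$ for $x>0$. As $F(0,y)=0$, we have $\int_0^\infty F^2s^{-3}dx=\int_0^\infty FF_xs^{-2}dx$. Now apply Cauchy--Schwarz.
\end{proof}

\begin{lemma}\label{lem:fixedk}
For $q\in\cC$ and each $k>0$,
\begin{gather}
|V|_2^2+k^2|q|_2^2+|\Omega|_2^2+\Omega(0)^2+\sup_y\frac{q^2}{y}\lesssim\cD,\qquad |\Omega|_w^2\lesssim\cD+\cK,\qquad h(0)^2\lesssim\cK,\label{b1}\\
\cE\lesssim\sqrt{\cH\cD},\label{b2}\\
|q(y)|\lesssim e^{-ky}|\Omega|_w\qquad\text{if }k\le1 .\label{b3}
\end{gather}
\end{lemma}

\begin{proof}
Apply \eqref{H1} to $V$ and to $kq$, and use $q^2\le y|V|_2^2$. The first formula for $\Omega$ in \eqref{alg} bounds $|\Omega|_2$ and $\Omega(0)=2\alpha V(0)$. The second bounds $|\Omega|_w$ on $y\ge1$. Also $|h(0)|\le\int|h'|$. This proves \eqref{b1}.

For \eqref{b2}, note that $\cE=-\la Z,q\ra=\la h,V\ra$.

For \eqref{b3}, write $\phi(y)=-\int\Gamma_k(y,s)\Omega(s)\,ds$, where
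\[
0\le\Gamma_k(y,s)=\frac{e^{-k|y-s|}-e^{-k(y+s)}}{2k}\le\min(y,s)\,e^{-k|y-s|}\le\min(y,1)\,e^{-ky}(1+s)e^{s}.
\]
Then use Cauchy--Schwarz and divide by $U\sim\min(y,1)$.
\end{proof}

\subsection{Bounds on Original Variables}

\begin{lemma}\label{lem:X}
For $q\in\cC$ and $\phi=Uq$, regarded as functions of $(x,y)$,
\begin{align}
\|\kappa^{-1}\nabla q\|+\|\kappa^{-1}\nabla q_x\|&\lesssim\tn q,\label{qk}\\
\|\phi\|_\cX+\|\Omega(\cdot,0)\|_{H^1(\mathbb R)}&\lesssim\tn q .\label{XC}
\end{align}
\end{lemma}

\begin{proof}
By Plancherel and \eqref{b1}, $\tn q$ controls $\|\Omega\|_w$ and $\|\Omega(\cdot,0)\|_{H^1}$. It also controls $\|\sqrt U\nabla^2F\|+\|\nabla F\|$ for $F=q$ and $F=q_x$. So \eqref{qk} follows from \eqref{H3}.

Hardy's inequality gives $\|U'F\|+\|gF\|\lesssim\|F/y\|\lesssim\|F_y\|$. The product rule then bounds $\|\nabla(UF)\|_{H^1}$. Finally, $\Omega_x=U\Delta q_x+2U'q_{xy}-gq_x$ and $\kappa^{-1}U\lesssim\sqrt U$, so \eqref{qk} bounds $\|\kappa^{-1}\Omega_x\|$.
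\end{proof}

\begin{lemma}\label{lem:emb}
If $\phi\in\cX$, then $\nabla\phi$ is continuous and tends to $0$ as $|z|\to\infty$. Moreover
\[
\|\nabla\phi\|_{L^\infty}+\|\nabla\phi_x\|_{L^2_xL^\infty_y}+\|\nabla^2\phi\|_{L^\infty_xL^2_y}+\|\kappa^{-3}\Omega\|_w\lesssim\|\phi\|_\cX .
\]
\end{lemma}

\begin{proof}
We have $\nabla\phi\in H^1_x(H^1_y)$ and $\nabla^2\phi\in H^1_x(L^2_y)$. All claims except the last bound follow from the one-dimensional Sobolev embedding. The last bound is \eqref{H4} applied to $\Omega$.
\end{proof}

\section{Linear Estimates}

In this section $q\in\cC$ and $\phi=Uq$.

\subsection{The Quotient Multiplier}

\begin{lemma}\label{lem:q}
For each $k>0$,
\begin{equation}\label{est:q}
\la\cL\phi,q\ra\ge-\frac k2\p_k\cE+\cD-\frac92\cE .
\end{equation}
\end{lemma}

\begin{proof}
\textit{Transport Terms:} The map $q\mapsto-Z$ is symmetric, with quadratic form $\cE$. Its $k$-derivative is multiplication by $2kU^2$. Therefore
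\[
\la\p_k(kZ),q\ra=-\cE-\frac k2\p_k\cE-k^2\int U^2q^2\ge-\frac k2\p_k\cE-2\cE .
\]

\medskip\noindent\textit{Prandtl Terms:} Expanding \eqref{Lk} in powers of $k$,
\[
B_k\phi=A'-2k^2\phi''+k^4\phi-k^2(f\phi)'-(1-2\beta)k^2U\phi,\qquad A:=\phi'''+f\phi''+(1-2\beta)U\phi' .
\]
Insert $\phi=Uq$ in $A$. The coefficient of $q$ is $U'''+fU''+(1-2\beta)UU'=0$, which leaves
\[
A=UV''+(3U'+fU)V'+\big(-3g+2fU'+(1-2\beta)U^2\big)V .
\]
Using $q(0)=U(0)=0$ and the formula for $g$ in \eqref{prof},
\[
\la A',q\ra=-\la A,V\ra=\int U(V')^2+\alpha V(0)^2+\int\Big(2\beta+\frac12fU'-\frac12U^2\Big)V^2 .
\]

\medskip\noindent\textit{Remaining Terms:} Integration by parts gives
\[
-2\la\phi'',q\ra=2\int UV^2+\int gq^2,\qquad -\la(f\phi)',q\ra=-\frac12\int(U^2+fU')q^2 .
\]
Hence
\[
\la B_k\phi-A',q\ra=\int U(2k^2V^2+k^4q^2)+k^2\int\Big(g-\frac12fU'+\Big(2\beta-\frac32\Big)U^2\Big)q^2 .
\]
Since $g\ge fU'\ge0$ and $\beta\ge0$, we obtain $\la B_k\phi,q\ra\ge(\cD-\cE)-\frac32\cE$. Adding the transport terms proves \eqref{est:q}.
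\end{proof}

\subsection{The Bernoulli Multiplier}

The second multiplier is $\chi_h(y):=\int_0^ywh$. For rapidly decaying $F$ we have $\la F,\chi_h\ra=\int\big(\int_y^\infty F\big)hw$. In particular $\la Z,\chi_h\ra=-\cH$, and
\begin{equation}\label{est:h}
\la\cL\phi,\chi_h\ra=-\frac k2\p_k\cH-\cH+\cJ,\qquad \cJ:=\la B_k\phi,\chi_h\ra .
\end{equation}

\begin{lemma}
We have
\begin{equation}\label{J}
\cJ=\Omega(0)h(0)+\cK+\int ghVw+(k^2+2\beta-1)\cH-k^2\int h\varrho w,
\end{equation}
where $\varrho:=\int_y^\infty\big((1-U)\Omega-g\phi\big)$ satisfies $|\varrho|_w^2\lesssim\cD$.
\end{lemma}

\begin{proof}
Since $\int_y^\infty\Omega=-h+\varrho$, formula \eqref{Lk} gives
\[
\int_y^\infty B_k\phi=-\frac{(w\Omega)'}{w}+k^2(h-\varrho)-(1-2\beta)(h+U'\phi).
\]
Multiply by $hw$ and integrate. By \eqref{alg},
\[
-\int(w\Omega)'h=\Omega(0)h(0)+\cK-\int q\,wg\,h' .
\]
By \eqref{prof}, $(1-2\beta)U'\phi\,w=q\,(wg)'$. The two terms containing $q$ thus add up to $-\int q(wgh)'=\int ghVw$. This proves \eqref{J}. Finally, \eqref{b1} and Lemma \ref{lem:prof} give $|\varrho(y)|\lesssim\sqrt\cD\,\la y\ra^2w^{-1}$.
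\end{proof}

The next lemma is the spectral gap of the linearized Prandtl operator.

\begin{lemma}\label{lem:gap}
Let $F$ be smooth, with $F=O(y^2)$ at $y=0$ and with $wF$, $wF'$ exponentially decaying. Then
\[
\mathcal I(F):=\int\Big(\frac{(F')^2}{U}+\frac{g}{U^2}F^2+(2\beta-1)F^2\Big)w\ \ge\ |F|_w^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{prof}, $wg'/U=-fwg/U+(1-2\beta)wU'$. Differentiate, using $(wU')'=w(fU'-g)$ and \eqref{prof} again:
\[
\Big(\frac{wg'}{U}\Big)'=-wg\Big(2-2\beta-\frac{fU'}{U^2}\Big).
\]
Since $g\ge fU'$, we also have $|g'/g|\le f+3U/f\lesssim y+1/y$. We may therefore expand $\int\frac wU(F'-Fg'/g)^2\ge0$ and integrate by parts, with no boundary terms:
\[
\int\frac wU(F')^2\ge-\int\frac{F^2}{g}\Big(\frac{wg'}{U}\Big)'=\int\Big(2-2\beta-\frac{fU'}{U^2}\Big)F^2w .
\]
Hence $\mathcal I(F)\ge\int\big(1+(g-fU')/U^2\big)F^2w\ge|F|_w^2$.
\end{proof}

\begin{lemma}
There are absolute constants $C_2,C_3\ge1$ such that, with $N^2:=\cD+\cH+\cK$,
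\begin{align}
\cJ&\ge\tfrac12\cK+\tfrac12k^2\cH-C_2\big(\cH+\la k\ra^2\cD\big)&&\text{for all }k>0,\label{Jhi}\\
\cJ&\ge\tfrac34\cH+\tfrac18\cK-C_3\,kN^2&&\text{for }0<k\le1 .\label{Jlo}
\end{align}
\end{lemma}

\begin{proof}[Proof of \eqref{Jhi}]
By \eqref{b1} and the boundedness of $g\sqrt w$,
\[
|\Omega(0)h(0)|\lesssim\sqrt{\cD\cK},\qquad \Big|\int ghVw\Big|\lesssim\sqrt{\cH\cD},\qquad k^2\Big|\int h\varrho w\Big|\lesssim k^2\sqrt{\cH\cD}.
\]
Insert these in \eqref{J} and use Young's inequality.
\end{proof}

\begin{proof}[Proof of \eqref{Jlo}]
By \eqref{b3} and \eqref{b1},
\[
\sup_y|\Pi|\lesssim kN,\qquad |\Pi'|\lesssim k^2U^2N .
\]
In particular $|h(0)|=|\Pi(0)|\lesssim kN$. Fix a smooth cutoff $\zeta(y)$, equal to $1$ on $[0,1]$ and supported in $[0,2]$. Put $F:=h-\zeta\Pi$. Then $F=U^2V=O(y^2)$ near $y=0$, and
\begin{equation}\label{Fh}
|F-h|_w+|U^{-1/2}(F-h)'|_w\lesssim kN .
\end{equation}
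Since $U^2V=F-(1-\zeta)\Pi$, we have
\[
ghV=\frac{g}{U^2}F^2+g\Pi\Big(\zeta V-\frac{(1-\zeta)F}{U^2}\Big).
\]
The integral of the last term against $w$ is $O(kN^2)$. So are the boundary term in \eqref{J} and the terms carrying $k^2$. Thus $\cJ\ge\mathcal I(F)-CkN^2$.

Lemma \ref{lem:gap} gives $\mathcal I(F)\ge|F|_w^2$. Directly from the definition, $\mathcal I(F)\ge|U^{-1/2}F'|_w^2-|F|_w^2$. Add $\frac78$ of the first inequality to $\frac18$ of the second, and use \eqref{Fh}.
\end{proof}

\subsection{Linear Combination}

\begin{proposition}\label{prop:coer}
There are smooth functions $\mu(k)\sim1$ and $\Lambda(k)\sim\la k\ra^2$ such that the multiplier $Mq:=\mu\,(\Lambda q+\chi_h)$ satisfies
\[
\int_0^\infty\la\cL\phi,Mq\ra\,dk\gtrsim\tn q^2\qquad\text{for all }q\in\cC .
\]
\end{proposition}

\begin{proof}
By \eqref{b2}, there is $C_1\ge1$ with $4\cE\le\frac12\cD+C_1\cH$. Set
\[
\lambda:=\frac1{8C_1},\qquad k_0:=\frac{\lambda}{16C_3},\qquad k_1:=(4C_2+8)^{1/2}.
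\]
Choose $\Lambda$ nondecreasing, with $\Lambda=\lambda$ for $k\le k_0/2$ and $\Lambda=4C_2\la k\ra^2$ for $k\ge k_0$. Choose $\mu\sim1$ nondecreasing, with $\gamma:=k\mu'/(2\mu)\ge C_2+5$ on $[k_0/2,k_1]$. Here $\mu'=d\mu/dk$.

Multiply \eqref{est:q} by $\mu\Lambda$ and \eqref{est:h} by $\mu$, and integrate by parts in $k$. The term containing $d\Lambda/dk$ is nonnegative, so
\[
\int_0^\infty\la\cL\phi,Mq\ra\,dk\ge\int_0^\infty\mu\,S\,dk,\qquad S:=\Lambda\big(\cD+(\gamma-4)\cE\big)+\big(\gamma-\tfrac12\big)\cH+\cJ .
\]
We bound $S$ from below in four ranges.
\begin{itemize}
\item For $k\le k_0/2$, \eqref{Jlo} gives $S\ge\frac\lambda2\cD+\frac18\cH+\frac18\cK-C_3kN^2\ge\frac\lambda4N^2$.
\item For $k_0/2\le k\le k_0$ we have $\gamma\ge4$ and $\Lambda\ge\lambda$, and \eqref{Jlo} gives the same bound.
\item For $k_0\le k\le k_1$, \eqref{Jhi} gives $S\ge3C_2\la k\ra^2\cD+\frac12\cK+(1+\frac12k^2)\cH$.
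\item For $k\ge k_1$ we have $4\cE\le\frac12\cD$, and \eqref{Jhi} gives $S\ge C_2\la k\ra^2\cD+\frac12\cK+\frac14k^2\cH$.
\end{itemize}
In each range $S\gtrsim\la k\ra^2(\cD+\cH)+\cK$.
\end{proof}

\section{Solving the Linear Problem}

We use the following form of the Lax--Milgram lemma.

\begin{lemma}[Lions {\cite[Ch.~III, Thm.~1.1]{Lions}}]\label{lions}
Let $H$ be a Hilbert space. Let $\cC\subset H$ be a subspace, not necessarily dense, with a norm $\tn\cdot$ such that $\|\cdot\|_H\le C\tn\cdot$. Let $\mathfrak b$ be a bilinear form on $H\times\cC$ such that $\mathfrak b(\cdot,q)$ is continuous on $H$ and $\mathfrak b(q,q)\ge c\tn q^2$, for each $q\in\cC$. Then for every $\tn\cdot$-bounded linear functional $\ell$ on $\cC$ there is $v\in H$ with $\mathfrak b(v,\cdot)=\ell$ and $\|v\|_H\le Cc^{-1}\|\ell\|$.
\end{lemma}

\begin{proposition}\label{prop:lin}
For each $G\in\cY$ there is a unique $\phi=:TG\in\cX$ which solves $\cL\phi=G$ in the sense of distributions on $\HH$. There is also $\tau\in H^1(\mathbb R)$ such that
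\[
\|\phi\|_\cX+\|\tau\|_{H^1}\lesssim\|G\|_\cY,
\]
and $\tau=\Omega(\cdot,0)$ on any interval of the wall near which $\phi$, $\bG$ and $G_0$ are smooth.
\end{proposition}

\begin{proof}
\step{Step 1: Source Terms.} We claim that
\begin{equation}\label{source}
|(G,Mq)|\lesssim\|G\|_\cY\tn q\qquad\text{for }q\in\cC .
\end{equation}
Write $Mq=(1-\p_x^2)\tilde q+\tilde\chi$, where $\tilde q:=\mu\Lambda\la k\ra^{-2}q$ and $\tilde\chi:=\mu\chi_h$. Then $\tilde q\in\cC$ and $\tn{\tilde q}\lesssim\tn q$. Integrating by parts once in $x$,
\[
|(G,(1-\p_x^2)\tilde q)|\le\|\bG\|\|\nabla\tilde q\|+\|yG_0\|\Big\|\frac{\tilde q}{y}\Big\|+\|\kappa\p_x\bG\|\|\kappa^{-1}\nabla\tilde q_x\|+\|\kappa G_0\|\|\kappa^{-1}\tilde q_{xx}\| .
\]
This is bounded by the right side of \eqref{source}, by \eqref{qk} and Hardy's inequality. Next, \eqref{H2} gives
\[
\|w^{-1/2}\nabla\tilde\chi\|^2+\|w^{-1/2}(y+y^{-1})\tilde\chi\|^2\lesssim\int_0^\infty\la k\ra^2\cH\,dk .
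\]
Since $\kappa^{-1}\la y\ra\lesssim y+y^{-1}$, this bounds $(G,\tilde\chi)$ and proves \eqref{source}.

\step{Step 2: A Weak Solution.} Let $H:=\cX\times H^1_{odd}(\mathbb R)$. Embed $\cC$ in $H$ by $q\mapsto(\phi,\Omega(\cdot,0))$. This embedding is bounded by \eqref{XC}. For $(\phi,\tau)\in H$, and $\chi$ vanishing at $y=0$, put
\[
\mathfrak a(\phi,\tau;\chi):=\iint\Big[\Omega(\Delta\chi-f\chi_y)+(1-2\beta)(Z\chi-U'\phi\chi_y)+Z\,\p_x(x\chi)\Big]+\int\tau\,\chi_y(x,0)\,dx .
\]
If $(\phi,\tau)$ comes from $\cC$, this equals $\iint\chi\,\cL\phi$.

For $q\in\cC$, the function $Mq$ is Schwartz in $x$, with all derivatives bounded in $y$. Also $\|\Omega\|_w+\|Z\|_w+\|U'\phi\|_w\lesssim\|\phi\|_\cX$. So $\mathfrak b((\phi,\tau),q):=\mathfrak a(\phi,\tau;Mq)$ is continuous on $H$ for each fixed $q$. It is coercive by Proposition \ref{prop:coer} and Plancherel. Lemma \ref{lions} and \eqref{source} now give $(\phi,\tau)\in H$, obeying the stated bound, such that
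\begin{equation}\label{weak}
\mathfrak a(\phi,\tau;\chi)=(G,\chi)\qquad\text{for all }\chi\in M\cC .
\end{equation}

\step{Step 3: The Range of $M$.} We show that $M\cC$ contains every $\chi(k,y)\in C_c^\infty((0,\infty)\times[0,\infty))$ with $\chi(k,0)=0$. For each $k$, consider the system
\begin{equation}\label{ode}
q'=\frac{\chi'/\mu-w\Pi}{\Lambda+wU^2},\qquad \Pi'=-k^2U^2q .
\end{equation}
Its coefficients are smooth on $[0,\infty)$. They converge, with all derivatives and faster than any exponential, to those of $q'=-\Pi$, $\Pi'=-k^2q$. The usual Volterra equation at $y=\infty$ gives a solution $(q_0,\Pi_0)$ of the homogeneous system which is asymptotic to $e^{-ky}(1,k)$, is smooth in $k$, and has exponentially decaying derivatives. For this solution
\[
(q_0\Pi_0)'=-\frac{w\Pi_0^2}{\Lambda+wU^2}-k^2U^2q_0^2 .
\]
Hence $q_0(0)\Pi_0(0)>0$, and so $q_0(0)\neq0$.

Take the solution of \eqref{ode} that vanishes for large $y$, and subtract a multiple of $(q_0,\Pi_0)$ to arrange $q(0)=0$. Then $\Pi=k^2\int_y^\infty U^2q$, and $wh=w(U^2q'+\Pi)=\chi'/\mu-\Lambda q'$. This shows that $wh$ decays exponentially. By \eqref{alg} so does $w\Omega$, and thus $q\in\cC$. Integrating in $y$ gives $Mq=\chi$.

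\step{Step 4: The Equation and the Wall Shear.} Let $\chi(x,y)\in C_c^\infty(\overline\HH)$ be odd and vanish at $y=0$. Multiply its transform by cutoffs $\zeta_n(k)\in C_c^\infty(0,\infty)$ such that $\zeta_n\to1$ and $k\,d\zeta_n/dk\to0$, boundedly and pointwise. The resulting $\chi_n$ lie in $M\cC$ and have a common compact support in $y$. Moreover $\chi_n\to\chi$ in $H^2$ and $x\p_x\chi_n\to x\p_x\chi$ in $L^2$. So \eqref{weak} holds for $\chi$. For even $\chi$ both sides vanish.

It follows that $\cL\phi=G$. Near a point of the wall where everything is smooth, integrating by parts in \eqref{weak} leaves $\int(\tau-\Omega(x,0))\chi_y(x,0)\,dx=0$. This identifies $\tau$.

\step{Step 5: Uniqueness.} Let $\phi\in\cX$ with $\cL\phi=0$. Then $\p_k(kZ)+B_k\phi=0$ as distributions in $(k,y)$. On a compact interval of frequencies $k>0$, the Green's function $\Gamma_k$ shows that $e^{cy}\phi\in L^2_kH^2_y$ for some $c>0$.

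Let $J_\sigma$ be a mollifier in the variable $\log k$, and let $\phi^\sigma:=J_\sigma\phi$. Since $J_\sigma$ commutes with $k\p_k$,
\[
\cL\phi^\sigma=-[k^2,J_\sigma]\big(2\phi''+(f\phi)'+(1-2\beta)U\phi\big)+[k^4,J_\sigma]\phi-\p_k\big(k[k^2,J_\sigma]U\phi\big).
\]
By Friedrichs' lemma, the right side tends to $0$ in $L^2$, locally in $k$ and with an exponential weight in $y$.

For fixed $k$ this is a fourth order ODE in $y$ whose coefficients grow at most linearly. Hence $\phi^\sigma(k,\cdot)$ lies in an exponentially weighted $H^4$. Also $\phi^\sigma$ is smooth in $k$ with values in $H^2_0$. This is all that the proof of Lemma \ref{lem:q} uses. Apply that lemma with $\cD\ge(1+k^2)\cE$, and let $\sigma\to0$. We get
\[
k\p_k\cE\ge(2k^2-7)\cE
\]
in the sense of distributions. So $k^7e^{-k^2}\cE$ is nonnegative and nondecreasing. It is also integrable, because $UV=\phi'-U'\phi/U$ and $yU'\le U$ give $\int\cE\,dk\lesssim\|\nabla\phi\|^2$. Hence $\cE=0$, and $\phi=0$.
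\end{proof}

\section{Bounds on Error Terms}

We treat two versions of \eqref{pert} together.
\begin{itemize}
\item[(I)] The equation as it stands. We set $\varsigma:=|\eps|$.
\item[(II)] The equation with $\ba,b,\mathcal R$ replaced by $\vartheta\ba,\vartheta b,\vartheta\mathcal R$. Here $R\ge1$, and $\vartheta=\vartheta_0(|z|/R)$ is a smooth cutoff equal to $0$ for $|z|\le R$ and to $1$ for $|z|\ge2R$. We set $\varsigma:=|\eps|R^{-1/2}$.
\end{itemize}
We use the same notation in both cases. Version (II) coincides with \eqref{pert} on $\{|z|>2R\}$. In both cases
\begin{equation}\label{coef}
|\ba|\lesssim\varsigma\kappa^{-2},\qquad|\nabla\ba|+|\ba|^2\lesssim\varsigma\kappa^{-4},\qquad|b|+y|\ba|\lesssim\varsigma\la y\ra .
\end{equation}
The last bound holds because $|b|+y|\ba|\lesssim|\eps|y/|z|$.

\subsection{Linear Error Terms}

\begin{lemma}\label{lem:errlin}
We have $\|\mathcal R\|_\cY\lesssim\varsigma$ and $\|\mathcal P\phi\|_\cY\lesssim\varsigma\|\phi\|_\cX$.
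\end{lemma}

\begin{proof}
Take $G_0=\mathcal R$. By Lemma \ref{lem:prof}, $|\mathcal R|\lesssim|\eps|\la y\ra^2w^{-1}|z|^{-1}$. The integral of $\kappa^2|z|^{-2}\la y\ra^2w^{-1}$ is $O(1)$ over $\HH$, and $O(R^{-1})$ over $\{|z|\ge R\}$. This gives the first bound.

For $\mathcal P\phi$, take $\bG=-2\ba\Omega$ and let $G_0$ be the remaining terms. By \eqref{coef},
\begin{gather*}
\|\bG\|_w\lesssim\varsigma\|\kappa^{-2}\Omega\|_w,\qquad\|\kappa\p_x\bG\|\lesssim\varsigma\big(\|\kappa^{-1}\Omega_x\|+\|\kappa^{-3}\Omega\|\big),\\
\|\kappa\la y\ra^{-1}G_0\|_w\lesssim\varsigma\big(\|\kappa^{-3}\Omega\|_w+\|U'\nabla\phi\|_w\big).
\end{gather*}
Now apply Lemma \ref{lem:emb}, and note that $U'\sqrt w$ is bounded.
\end{proof}

\subsection{Nonlinear Error Terms}

\begin{lemma}\label{lem:errnl}
We have $\|\mathcal Q[\phi,\tilde\phi]\|_\cY\lesssim\|\phi\|_\cX\|\tilde\phi\|_\cX$.
\end{lemma}

\begin{proof}
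Take $\bG=-\tilde\Omega\nabla^\perp\phi$ and $G_0=\tilde\Omega\,\ba\cdot\nabla^\perp\phi$. Then
\begin{gather*}
\|\bG\|_w+\|\kappa G_0\|_w\lesssim\|\nabla\phi\|_{L^\infty}\|\kappa^{-1}\tilde\Omega\|_w,\\
\|\p_x\bG\|\le\|\nabla\phi\|_{L^\infty}\|\tilde\Omega_x\|+\|\nabla\phi_x\|_{L^2_xL^\infty_y}\|\tilde\Omega\|_{L^\infty_xL^2_y}.
\end{gather*}
Lemma \ref{lem:emb} bounds each factor.
\end{proof}

\section{The Fixed Point and Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{thm:2} and of Theorem \ref{thm:1}, except (ii)]
\leavevmode

\step{Step 1: Contraction.} By Proposition \ref{prop:lin}, a function $\phi\in\cX$ solves (I) or (II) if and only if
\[
\phi=-T\big(\mathcal R+\mathcal P\phi+\mathcal Q[\phi,\phi]\big).
\]
By Lemmas \ref{lem:errlin} and \ref{lem:errnl}, there is an absolute constant $C_*\ge1$ such that the right side has norm at most $C_*(\varsigma+\varsigma\|\phi\|_\cX+\|\phi\|_\cX^2)$. Its Lipschitz constant on the ball of radius $c_*$ is at most $C_*(\varsigma+2c_*)$.

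Take $c_*:=1/(8C_*)$. If $\varsigma\le c_*/(4C_*)$, there is exactly one fixed point in this ball, and
\begin{equation}\label{small}
\|\phi\|_\cX+\|\tau\|_{H^1}\lesssim\varsigma\le|\eps| .
\end{equation}
The condition on $\varsigma$ holds in case (I) if $\delta_*$ is small. It holds in case (II), for all $\beta\in[0,2)$, if $R$ is a large absolute constant. This also proves (iii).

\step{Step 2: Regularity.} Let $O:=\overline\HH\setminus\{0\}$ in case (I), and $O:=\overline\HH\cap\{|z|>2R\}$ in case (II). On $O$, the function $\psi=xf+\phi$ is an $H^2_{loc}$ solution of \eqref{psi}, and $\nabla\psi$ is locally bounded. Interior and boundary regularity for the Dirichlet problem for $\Delta^2$ (see \cite{ADN}) show that $\psi\in C^\infty(O)$. Hence $\tau=\Omega(\cdot,0)$ there.

The interior of $O$ is simply connected, so the vorticity equation yields a pressure. Thus $\bu=\nu\nabla_{X,Y}^\perp\psi$ solves \eqref{NS} in the corresponding region.

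\step{Step 3: Asymptotics.} The map \eqref{zdef} is conformal, and $|\nabla(xy)|=|z|$. Therefore
\[
\frac{|\bu-\bu_{FS}|}{|\bu_E|}=\frac{|\nabla\phi|}{|z|},\qquad\frac{\tau_w}{\tau_{FS}}=\frac{\Delta\psi(x,0)}{\alpha x}=1+\frac{\tau(x)}{\alpha x}.
\]
Part (i) follows from \eqref{small}, Lemma \ref{lem:emb} and the embedding $H^1(\mathbb R)\subset C_0(\mathbb R)$. In case (II), take $R_*\ge4R^2$ so large that \eqref{main} forces $\tau_w>0$. This proves Theorem \ref{thm:2}.

\step{Step 4: The Tip.} Consider case (I), with $\delta_*<1/2$. By Lemma \ref{lem:emb} and Hardy's inequality in $y$,
\[
\sup_{|x|\le1}\int_0^1\big(|\nabla^2\psi|^2+y^{-2}|\nabla\psi|^2\big)\,dy<\infty .
\]
In particular $|\nabla\psi|\le C\sqrt y$ near the origin. Since $|\bu|$ is a constant multiple of $|z|^{-\eps}|\nabla\psi|$, the velocity tends to $0$ at the tip. The Dirichlet integral of $\bu$ near the tip is at most a constant times
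\[
\iint_{|z|<1}|z|^{-2\eps}\big(|\nabla^2\psi|^2+|z|^{-2}|\nabla\psi|^2\big),
\]
which is finite because $2\eps<1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $\nabla^\perp(xf)=U(y)\nabla^\perp(xy)+(0,yU-f)$. The function $yU-f$ increases from $0$ to $\int_0^\infty(1-U)\lesssim1$.

Next, $\eta=|z|\arg z$ and $y=|z|\sin(\arg z)$, with $0\le\arg z\le\pi/2$. Hence $0\le|z|(\eta-y)\lesssim y^2$, and
\[
|z|\,|U(\eta)-U(y)|\lesssim y^2U'(y).
\]
The right side is bounded, and tends to $0$ as $y\to\infty$. Combine these facts with (i) and the identity $|\bu_E|/|z|=\sqrt{(1+m)\nu/2}\;r^{(m-1)/2}$.
\end{proof}

\section{Absence of Separation \& Proof of Theorem \ref{thm:1}(ii)}

The bound \eqref{main} gives no sign for $\tau_w$ very close to the tip. There we use an iteration over scales, in the manner of Campanato. It shows that $\psi$ stays close to a positive multiple of the Stokes flow $P:=xy^2$.

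Let $B:=\HH\cap\{|z|<1\}$, $\|F\|_*:=\|\nabla^2F\|_{L^2(B)}$, and $\psi_s(z):=\psi(sz)$ for $0<s\le1$. Since $|\nabla\psi|\lesssim1$ on $B$, equation \eqref{psi} gives
\begin{equation}\label{scaled}
\Delta^2\psi_s=\dv\big((2\ba+\mathbf v_s)\Delta\psi_s\big)-\big(|\ba|^2+\ba\cdot\mathbf v_s\big)\Delta\psi_s\quad\text{in }B,\qquad|\mathbf v_s|\lesssim s,
\end{equation}
where $\mathbf v_s:=\nabla^\perp\psi_s$. Given $\delta\in(0,1)$, call a scale $s$ \emph{good} if $\|\psi_s-cP\|_*\le\delta c$ for some $c>0$.

\begin{lemma}\label{lem:iter}
There are absolute constants $\sigma\in(0,\frac12]$ and $\delta\in(0,1)$ such that, if $s$ is good and $|\eps|+s\le\delta\sigma^3$, then:
\begin{itemize}
\item[(a)] $\sigma s$ is good;
\item[(b)] $\Delta\psi(x,0)>0$ for $\sigma s/2\le x\le s/2$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of (a)]
For $\chi\in H^2_0(B)$, Hardy's inequality gives $\|\nabla\chi/y\|+\|\chi/y^2\|\lesssim\|\chi\|_*$. Since $|\ba|\le2|\eps|/y$ and $\|\psi_s\|_*\lesssim c$, the right side of \eqref{scaled} has $H^{-2}(B)$ norm $\lesssim(|\eps|+s)c$. So the solution $\xi\in H_0^2(B)$ of $\Delta^2\xi=\Delta^2\psi_s$ satisfies $\|\xi\|_*\lesssim\delta\sigma^3c$.

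The function $F:=\psi_s-cP-\xi$ is biharmonic and odd in $x$. It has zero Dirichlet data on $y=0$, and $\|F\|_*\lesssim\delta c$. By boundary regularity, its $C^4$ norm on $\frac12B$ is $\lesssim\delta c$. Its cubic Taylor polynomial at the origin is divisible by $y^2$ and odd in $x$, so it equals $c'P$ with $|c'|\lesssim\delta c$. Hence $|\nabla^2(F-c'P)|\lesssim\delta c|z|^2$ on $\frac12B$, and
\[
\|\psi_{\sigma s}-(c+c')\sigma^3P\|_*=\sigma\|\nabla^2(F-c'P+\xi)\|_{L^2(\sigma B)}\le C\delta c\,\sigma^4 .
\]
Fix $\sigma\le\frac12$ with $C\sigma\le\frac12$. Then take $\delta$ so small that $|c'|\le c/2$. The scale $\sigma s$ is good, with constant $(c+c')\sigma^3$.
\end{proof}

\begin{proof}[Proof of (b)]
Near the segment $[\sigma/2,1/2]\times\{0\}$, the coefficients on the right of \eqref{scaled} are bounded by $C_\sigma(|\eps|+s)$. Apply the local boundary estimates for $\Delta^2$, first in $H^3$ and then in $W^{3,4}\subset C^2$. They bound $\psi_s-cP$ in $C^2$ near the segment by $C_\sigma(\delta+|\eps|+s)c\le2C_\sigma\delta c$. On the segment, $\Delta P=2x\ge\sigma$. After decreasing $\delta$ in terms of $\sigma$, we get $\Delta\psi_s>0$ there.
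\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}(ii)]
We have $|\nabla^2(xf-\frac\alpha2P)|\lesssim|z|^2$ on $B$. Together with \eqref{small}, this gives
\[
\big\|\psi_s-\tfrac\alpha2s^3P\big\|_*\lesssim s^4+s|\eps| .
\]
So there is an absolute $s_0\le\delta\sigma^3/2$ which is good whenever $\delta_*$ is small enough. We may assume $\delta_*\le\delta\sigma^3/2$. By Lemma \ref{lem:iter}, every scale $\sigma^ns_0$ is good, and $\Delta\psi(x,0)>0$ for $0<x\le s_0/2$.

For $x\ge s_0/2$ we have $\Delta\psi(x,0)=\alpha x+\tau(x)\ge\alpha s_0/2-C|\eps|$. This is positive after decreasing $\delta_*$ once more.
\end{proof}

\appendix

\section{Uniform Bounds on the Falkner--Skan Profiles}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:prof}]
By \eqref{prof}, $U$ is concave and $U'\le\alpha/w$. Concavity gives $0\le fU'\le yU'\le U\le1$. Multiply \eqref{FSode} by $U'$ and integrate:
\[
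\frac{\alpha^2}{2}=\int f(U')^2+\frac{2\beta}{3}\le1+\frac43 .
\]
Integrating \eqref{FSode} itself, and using $U'\le\alpha$,
\[
\alpha=\int U(1-U)+\beta\int(1-U^2)\ge\int U(1-U)\ge\frac1\alpha\int U(1-U)U'=\frac1{6\alpha}.
\]
So $\alpha\sim1$.

Let $U(y_*)=\frac12$. By concavity, $\alpha\ge\int_0^{y_*}U(1-U)\ge y_*/8$. Thus $y_*\lesssim1$, $U\sim\min(y,1)$, and $f\ge(y-y_*)/2$.

Since $f$ is increasing, $w(y+s)\ge w(y)w(s)$. This gives the bound on $\int_y^\infty\la s\ra^nw^{-1}$. Then $1-U=\int_y^\infty U'\lesssim w^{-1}$, and the bounds on $y-f=\int_0^y(1-U)$ and on $g$ follow. The statement on higher derivatives follows by induction from \eqref{prof} and $(w(1-U))'=fw(1-U)-wU'$.
\end{proof}

\end{document}
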